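\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\brho}{\bar\rho}
\newcommand{\bu}{\bar u}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\negl}{\mathrm{negl.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Linearization principle for steady compressible viscous flow past a body}
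\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For steady barotropic Navier--Stokes flows past a three-dimensional body, at arbitrary Reynolds and Mach number, we prove that spectral stability implies nonlinear asymptotic stability and that spectral instability implies nonlinear instability, although there is no spectral gap. The results hold for Lions--Feireisl weak solutions of small relative energy, and include decay at the heat kernel rate for integrable perturbations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

In this paper, we justify the method of linearization for steady flows of a viscous compressible fluid past a body, with no restriction on their size. A flow with no unstable or neutral mode is shown to be nonlinearly asymptotically stable, and a flow with an unstable mode to be nonlinearly unstable. The perturbed flows are weak solutions, and may contain vacuum and unbounded densities. This carries over to compressible fluids the eigenvalue criteria of \cite{Saz,DN,N2} for incompressible flow, and dispenses with the smallness of the underlying flow required in the compressible analyses \cite{MN,KS,ST1,ST2}.

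Let $\Omega\subset\R^3$ be the connected exterior of a compact body with smooth boundary. Consider the barotropic Navier--Stokes equations
\begin{equation}\label{NS}
\begin{gathered}
\rho_t+\dv(\rho u)=0,\qquad (\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)=\cA u+\rho f,\\
u|_{\partial\Omega}=0,\qquad (\rho,u)\to(\rho_\infty,u_\infty)\quad\text{as } |x|\to\infty,
\end{gathered}
\end{equation}
where $\cA:=\mu\Delta+\mu'\nabla\dv$, $\mu>0$, $\mu'\ge\mu/3$, and $f=f(x)$ is a body force, possibly zero. Let $(\brho,\bu)$ be a steady solution, and set $\omega:=|\nabla\brho|+|\nabla\bu|+|\nabla^2\bu|$. We assume:

\medskip
(A1) $p\in C^1[0,\infty)\cap C^2(0,\infty)$, $p(0)=0$, $p'>0$ on $(0,\infty)$, and for some $\gamma>3/2$ the quantity $\rho^{1-\gamma}p'(\rho)$ has a finite positive limit as $\rho\to\infty$.

(A2) $\brho\in C^1(\overline\Omega)$, $\bu\in C^2(\overline\Omega)$, $\inf\brho>0$, $\omega\in L^{3/2}(\Omega)$, and $\omega(x)\to0$ as $|x|\to\infty$.

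\medskip\noindent
For rates of decay only, we use in addition:

\medskip
(A3) $\omega\in L^{q_0}(\Omega)$ for some $6/5\le q_0<3/2$.

\medskip\noindent
These conditions are modeled on the Oseen wake, whose gradient lies in $L^q$ near infinity for every $q>4/3$ \cite{G}. The velocity $u_\infty$ may be subsonic, sonic, or supersonic.

In the variables $s=(\rho-\brho)/\brho$, $v=u-\bu$, the linearized operator is
\begin{equation}\label{L}
L\begin{pmatrix}s\\ v\end{pmatrix}:=
\begin{pmatrix}
-\bu\cdot\nabla s-\brho^{-1}\dv(\brho v)\\
-\bu\cdot\nabla v-v\cdot\nabla\bu-\nabla(p'(\brho)s)+\brho^{-1}(\cA v-s\cA\bu)
\end{pmatrix}.
\end{equation}
As an operator on $L^2(\Omega)$, it has domain $\{W\in L^2\times H^1_0:LW\in L^2\}$. The spectrum of its constant-coefficient limit at infinity reaches $\lambda=0$, so no spectral gap is available.

Let $\dot H^1:=\{\ell\in L^6(\Omega):\nabla\ell\in L^2\}$, and let $\dot H^1_0$ be the subspace with zero trace. Writing $\|\cdot\|_q$ for the $L^q$ norm, define Hilbert spaces $Y:=L^2+\dot H^1$ and $X:=Y\times(\dot H^1_0)^3$ by
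\begin{equation}\label{norms}
\|s\|_Y^2:=\min_{s=h+\ell}\big(\|h\|_2^2+\|\nabla\ell\|_2^2\big),\qquad
\|(s,v)\|_X^2:=\|s\|_Y^2+\|\nabla v\|_2^2 .
\end{equation}
Our {\it spectral stability condition} is:

\medskip
($\mathcal D$) For $\Re\lambda\ge0$, the equation $LW=\lambda W$ has no nonzero distributional solution $W\in X$.
\medskip

\noindent
For $\lambda\ne0$ this says only that $\lambda$ is not an $L^2$ eigenvalue (Lemma \ref{speclem}). For $\lambda=0$ it says that the steady flow is nondegenerate in the class of finite Dirichlet integral. We assume nothing about the essential spectrum, the resolvent, or the semigroup of $L$.

\subsection{Main results}\label{s:main}
Put $H(\rho):=\rho\int_1^\rho p(z)z^{-2}dz$ and
\begin{gather*}
\sigma:=\rho-\brho,\qquad v:=u-\bu,\qquad m:=\rho v,\qquad Z:=(\sigma,m),\\
P:=p(\rho)-p(\brho),\qquad \Pi:=P-p'(\brho)\sigma,\qquad
H(\rho|\brho):=H(\rho)-H(\brho)-H'(\brho)\sigma .
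\end{gather*}
Unmarked integrals are over $\Omega$. Let $a(v,\varphi):=\int(\mu\nabla v:\nabla\varphi+\mu'\dv v\dv\varphi)$. The {\it relative energy} $E$, its production $\cR$, and the energy balance $J$ are
\begin{equation}\label{E}
\begin{gathered}
E:=\int\Big(\frac{|m|^2}{2\rho}+H(\rho|\brho)\Big),\qquad
\cR:=-\int\Big(\rho(v\cdot\nabla\bu)\cdot v+\Pi\dv\bu+\frac{\sigma}{\brho}\,v\cdot\cA\bu\Big),\\
J(t):=E(t)+\int_0^t\big(a(v,v)-\cR\big)\,d\tau .
\end{gathered}
\end{equation}
Where $\rho=0$, the quotient $|m|^2/\rho$ is $0$ if $m=0$ and $+\infty$ otherwise. For smooth, decaying perturbations $J$ is constant; see \cite{FJN}.

\begin{definition}\label{weakdef}
A {\it weak solution} is a pair $(\rho,u)$ on $[0,\infty)\times\Omega$ with the following properties.

(i) $0\le\rho\in C([0,\infty);L^1_{\rm loc}(\overline\Omega))$, $v\in L^2_{\rm loc}([0,\infty);\dot H^1_0)$, $m$ is weakly continuous in $t$ with values in $L^1_{\rm loc}(\overline\Omega)$, and $E$ is locally bounded.

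(ii) The momentum equation holds in distributions. The renormalized continuity equation $\Phi(\rho)_t+\dv(\Phi(\rho)u)+(\rho\Phi'(\rho)-\Phi(\rho))\dv u=0$ holds against $C^1_c((0,\infty)\times\overline\Omega)$ for all $\Phi\in C^1[0,\infty)$ that are affine for large $\rho$.

(iii) $J(t)\le E(0)$ for all $t\ge0$.

\noindent
It is {\it admissible} if also $J(t)\le J(t')+E(0)e^{-t'}$ for all $0\le t'\le t$.
\end{definition}

Admissibility is weaker than the strong energy inequality, which asks that $J$ be nonincreasing, and it can always be achieved (Proposition \ref{exist}). Write $\Omega_R:=\Omega\cap\{|x|<R\}$.

\begin{theorem}[Stability]\label{main1}
Assume {\rm (A1)}, {\rm (A2)}, and $(\mathcal D)$. There are $\eps_0,C>0$ such that every weak solution with $E(0)\le\eps_0$ satisfies
\begin{equation}\label{mainest}
\sup_{t\ge0}E(t)+\int_0^\infty\|\nabla v\|_2^2\,dt\le CE(0),\qquad
\lim_{t\to\infty}\frac1t\int_t^{2t}E\,d\tau=0,
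\end{equation}
and, for each $R$,
\begin{equation}\label{locest}
\int_0^\infty\!\!\int_{\Omega_R}\big(\rho|v|^2+H(\rho|\brho)\big)\,dx\,dt\le C_RE(0).
\end{equation}
If the solution is admissible, then $E(t)\to0$ as $t\to\infty$. If in addition {\rm (A3)} holds and $Z(0)\in L^1$, then
\begin{equation}\label{rate}
E(t)\le C(1+t)^{-3/2}\big(E(0)+\|Z(0)\|_1^2\big).
\end{equation}
\end{theorem}

\begin{theorem}[Instability]\label{main2}
Assume {\rm (A1)}, {\rm (A2)}, and that $L$ has an $L^2$ eigenvalue with positive real part. Then there are $\delta,C>0$ and, for small $\eps>0$, initial data with $E(0)\le C\eps^2$ such that every weak solution with these data has $E(t)>\delta$ for some $t\le C|\log\eps|$. The initial values of $(\sigma/\brho,v)$ may be taken in $C_c^\infty(\Omega)$, tending to zero in every $H^k$ as $\eps\to0$.
\end{theorem}

The next result shows that the solution class and condition ($\mathcal D$) are not vacuous.

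\begin{proposition}\label{exist}
Assume {\rm (A1)} and {\rm (A2)}.

{\rm (i)} Every initial pair $(\rho_0,m_0)$ with $\rho_0\ge0$ and $E(0)<\infty$ generates an admissible weak solution.

{\rm (ii)} Condition $(\mathcal D)$ holds if $\|\omega\|_{3/2}+\|\omega\|_\infty$ is sufficiently small, depending on $\Omega,p,\mu,\mu',\rho_\infty$.
\end{proposition}

\begin{remark}
Condition ($\mathcal D$) is close to necessary. By Lemma \ref{tangent}, the bounds \eqref{mainest}--\eqref{locest} cannot both hold if $L$ has an $L^2$ eigenvalue with $\Re\lambda\ge0$. The only part of ($\mathcal D$) not shown to be necessary for them is the absence of steady modes in $X\setminus L^2$.
\end{remark}

\subsection{Discussion and open problems}\label{s:disc}
For incompressible weak solutions in bounded domains, the linearization principle goes back to Sattinger \cite{Sat}. For incompressible flow in unbounded domains with nonzero velocity at infinity, spectral criteria were obtained by Sazonov \cite{Saz}, Deuring and Neustupa \cite{DN}, and Neustupa \cite{N2}. These are the closest predecessors of Theorem \ref{main1}.

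For compressible fluids, Matsumura and Nishida \cite{MN} and Kobayashi and Shibata \cite{KS} studied smooth perturbations of a fluid at rest in an exterior domain. Shibata and Tanaka \cite{ST1,ST2} treated small steady flows in $\R^3$; see also the recent preprints \cite{T,HC}. Steady flows past a body were constructed for small data by Novotn\'y and Padula \cite{NP}. Spectral criteria at large amplitude are known for shock profiles \cite{MZ}, where the resolvent can be studied by ODE methods. To our knowledge, there was no such criterion for a large compressible flow in an exterior domain, for either strong or weak solutions.

There are two obstacles. First, the density is not smoothed, so the term $\int\Pi\dv\bu$ in $\cR$ is neither small nor compact. We absorb it by adding to $E$ a large multiple of a localized $\rho\log\rho$ entropy, which is damped through the effective viscous flux of Hoff and Lions \cite{Ho,Li}. We also use a Bogovskii correction of the energy, as Fang, Zi, and Zhang \cite{FZZ} do near a constant state. This gives a damping estimate modulo compact terms (Proposition \ref{damping}).

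Second, the compact terms must be controlled without a spectral gap. For this we carry in the nonlinear iteration a time-integrated, spatially localized, or ``vertical,'' estimate, a technique used for undercompressive shocks by Yang and Zumbrun \cite{YZ}. A local time-integrability condition appears also in Neustupa's incompressible criterion \cite{N1}. Our estimate (Proposition \ref{vertical}) is derived from the injectivity of $\lambda-L$ alone. It uses the equations only against finitely many smooth test functions, and so applies to weak solutions. Time decay then follows by a form of Schonbek's Fourier splitting \cite{Sch}.

As in any linearization principle, the steady flow is taken as given. Constructing large unforced flows satisfying (A2), and checking ($\mathcal D$) for them, are separate problems. We also do not treat heat-conducting fluids, or plane flows, for which the wake is not a compact perturbation in the sense used below.

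\section{Preliminaries}\label{s:prelims}
From now on (A1) and (A2) are in force. Constants never depend on the perturbed solution or on time. Fix $R_0$ large and $\eta\in C_c^\infty(\{|x|<R_0\})$ equal to $1$ near the body, and set $\zeta:=1-\eta$. Fix a smooth nonincreasing function $\theta$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$.

Let $\omega_1:=|\brho-\rho_\infty|+|\bu-u_\infty|$, which belongs to $L^3\cap L^\infty$ by Sobolev's inequality. The no-slip condition enters through the following lemma.

\begin{lemma}\label{cutoff}
Let $\eps>0$. Then $|\dv\bu|\le\eps$ outside some compact subset of $\Omega$. Moreover, for every compact $K\subset\Omega$ there is $\chi\in C^1_c(\Omega)$ with $0\le\chi\le1$, $\chi=1$ on $K$, and $|\bu\cdot\nabla\chi|\le\eps$.
\end{lemma}

\begin{proof}
The function $\dv\bu=-\bu\cdot\nabla\log\brho$ vanishes on $\partial\Omega$ and at infinity. With $d:={\rm dist}(x,\partial\Omega)$ and $R$ large, take $\chi:=\theta(|x|/R)\,\theta(\log(1/d)/\log R)$. Since $|\bu|\lesssim\min(d,1)$, we have $|\bu\cdot\nabla\chi|\lesssim1/\log R$.
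\end{proof}

\subsection{Nonlinear perturbation equations}\label{s:nlin}
To allow for shifts in time, we call $(\rho,u)$ an {\it $\cE$-solution} if it satisfies (i)--(ii) of Definition \ref{weakdef} and $J(t)\le\cE$ for all $t\ge0$. In particular, $E(0)\le\cE$. Subtracting the steady equations gives
\begin{equation}\label{perteq}
\sigma_t+\dv(\sigma\bu+m)=0,\qquad
m_t+\dv(m\otimes u)+\nabla P-\cA v=\sigma g-m\cdot\nabla\bu,
\end{equation}
where $\dv(m\otimes u)=\sum_j\partial_j(u_jm)$ and $g:=(\nabla p(\brho)-\cA\bu)/\brho=O(\omega)$.

Let $B$ be smooth and nondecreasing, with $B(z)=z-1$ on $[0,2]$, $B\le2$, and $B$ constant on $[3,\infty)$. Define
\[
z:=\rho/\brho,\qquad b:=B(z),\qquad r:=\rho\,\mathbf 1_{\{z>2\}},\qquad
\beta:=z\int_1^z\frac{B(y)}{y^2}\,dy\ge0,\qquad W:=(b,v).
\]
Thus $\beta=z\log z-z+1$ for $z\le2$, $\beta$ is affine for $z\ge3$, and $z\beta'-\beta=b$.

Approximating $\Phi(\rho/\brho(x))$ in $C^1$ by sums of products of functions of $x$ and of $\rho$, and using $\dv(\brho\bu)=0$, we obtain from the renormalized equation
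\begin{equation}\label{renorm}
\Phi(z)_t+\dv(\Phi(z)u)-\Phi(z)\dv u+z\Phi'(z)\brho^{-1}\dv(\brho v)=0 .
\end{equation}
Taking $\Phi=\beta(\cdot+\eps)$ and letting $\eps\to0$ gives
\begin{equation}\label{betaeq}
(\brho\beta)_t+\dv(\brho\beta u)+b\dv(\brho v)=0 .
\end{equation}

For $s\in Y$, the minimizing decomposition $s=h+\ell$ in \eqref{norms} satisfies $-\Delta\ell=h$ and $\partial_n\ell|_{\partial\Omega}=0$. Hence $\|\nabla\ell\|_{H^1}\lesssim\|s\|_Y$ by elliptic regularity. If $s\in L^2$, then $\ell=\Lambda s$, where $\Lambda:=(1-\Delta)^{-1}$ with Neumann condition. We use the classical bounds
\begin{equation}\label{neumann}
\|\Lambda s\|_{W^{2,q}}\le C_q\|s\|_q,\qquad \|\Lambda\dv F\|_{W^{1,q}}\le C_q\|F\|_q,\qquad 2\le q<\infty,
\end{equation}
in which $\dv F$ is the functional $\psi\mapsto-\int F\cdot\nabla\psi$.

For a solution of the nonlinear problem, $b=h+\ell$ always denotes this decomposition of $b$. The {\it dissipation} is
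\[
D:=\|W\|_X^2+\int r^\gamma=\|\nabla v\|_2^2+\|\nabla\ell\|_2^2+\int G,\qquad G:=h^2+r^\gamma,
\]
and we write
\[
E_*:=\min(E,D),\qquad y_\kappa(t):=\int_0^te^{-\kappa\tau}D(\tau)\,d\tau .
\]
Finally, \eqref{renorm} with $\Phi=B$ reads, against test functions in $H^1(\Omega)$,
\begin{equation}\label{beq}
b_t=-\dv(bv+h\bu)+f_0,\qquad
f_0:=-\bu\cdot\nabla\ell+h\dv\bu+b\dv v-zB'(z)\brho^{-1}\dv(\brho v).
\end{equation}

\subsection{Linearized estimates}\label{s:lin}
In this subsection functions are complex valued, and $*$ denotes conjugation. Give $L^2$ the inner product $(\cdot,\cdot)_0$ with norm $\|(s,v)\|_0^2:=\int\brho\,(p'(\brho)|s|^2+|v|^2)$.

Let $W=(s,v)$ lie in the domain of $L$. Then $\bu\cdot\nabla s\in L^2$, so $\bu\cdot\nabla|s|^2=2\Re(s^*\bu\cdot\nabla s)$ in $\Omega$ by Friedrichs' commutator lemma. The cutoffs of Lemma \ref{cutoff} allow us to integrate by parts. The acoustic terms cancel, and $\bu\cdot\nabla p'(\brho)=-\brho p''(\brho)\dv\bu$. We obtain
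\begin{equation}\label{linen}
\Re\lambda\,\|W\|_0^2+\mu\|\nabla v\|_2^2\le C\int\big(|\dv\bu||s|^2+\omega|W||v|\big)+\Re\big((\lambda-L)W,W\big)_0 .
\end{equation}
In particular, $L$ is closed and has no eigenvalue of large real part.

\begin{lemma}\label{speclem}
{\rm (i)} If $W\in X$, $LW=\lambda W$, and $\lambda\ne0$, then $W\in L^2$.

{\rm (ii)} The eigenvalues of $L$ in $\{\Re\lambda>0\}$ form a discrete set.
\end{lemma}

\begin{proof}
(i) Write $W=(h+\ell,v)$. Since $\omega\in L^3\cap L^\infty$, every term in \eqref{L} lies in $H^{-1}(\Omega)$. Hence $\zeta W\in H^{-1}(\R^3)$. So $(\zeta\ell,\zeta v)$ lies in $H^{-1}(\R^3)$ and has gradient in $L^2$, and therefore lies in $L^2$.

(ii) Let $\Re\lambda>0$, and suppose that $\|W_n\|_0=1$, $W_n\rightharpoonup0$, and $(\lambda-L)W_n\to0$ in $L^2$. By \eqref{linen}, $v_n\rightharpoonup0$ in $H^1$, so $\int\omega|W_n||v_n|\to0$. The second equation gives $\nabla(\brho p'(\brho)s_n)-\cA v_n\to0$ in $H^{-1}_{\rm loc}(\Omega)$. Taking the divergence and using interior elliptic regularity, we find
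\[
\brho p'(\brho)s_n-\nu\dv v_n\to0\quad\text{in }L^2_{\rm loc}(\Omega),\qquad \nu:=\mu+\mu' .
\]
Multiplying the first equation by $\chi\brho s_n^*$, with $\chi$ as in Lemma \ref{cutoff}, we deduce
\[
\int\chi\brho\big(\Re\lambda+\nu^{-1}\brho p'(\brho)\big)|s_n|^2=\frac12\int\brho|s_n|^2\,\bu\cdot\nabla\chi+o(1)\le C\eps+o(1).
\]
Thus $s_n\to0$ in $L^2_{\rm loc}(\Omega)$, and so $\int|\dv\bu||s_n|^2\to0$. This contradicts \eqref{linen}.

It follows that $\lambda-L$ has closed range and finite-dimensional kernel throughout $\{\Re\lambda>0\}$. The nullity of such a family is constant on a connected open set, apart from isolated points \cite[IV.5.6]{Ka}. The constant is zero, by \eqref{linen} for large $\Re\lambda$.
\end{proof}

A {\it compact seminorm} is a function $\cN(W)=\|QW\|$, where $Q$ is a compact operator from $X$ to a Hilbert space. Any finite sum of compact seminorms is bounded by a single one. By Rellich's theorem, $\|v\|_{L^2(\Omega_R)}$ and $\|\ell\|_{H^1(\Omega_R)}$ are compact seminorms. So are $\|\omega^{1/2}v\|_2$ and $\|\omega^{1/2}\ell\|_2$. Indeed, multiplication by $\omega^{1/2}$ is compact from $\dot H^1$ to $L^2$, as one sees by approximating $\omega^{1/2}$ in $L^3$ by bounded functions of bounded support.

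We say that a compact set $\Sigma\subset[0,\infty)$ is {\it free} if $\lambda-L$ is injective on $X$ whenever $2\Re\lambda\in\Sigma$. Under ($\mathcal D$), every such compact set is free. Let $\langle\cdot,\cdot\rangle$ be the distributional pairing, and fix a sequence $\psi_k\in C_c^\infty(\Omega;\R^4)$ that is annihilated by no nonzero distribution.

\begin{lemma}\label{reslem}
Let $\Sigma$ be free, $\cN$ a compact seminorm, and $\eps>0$. There is $n$ such that, for all $W\in X$ and $2\Re\lambda\in\Sigma$,
\[
\cN(W)\le\eps\|W\|_X+\frac{n}{1+|\lambda|}\sum_{k\le n}\big|\langle\brho(\lambda-L)W,\psi_k\rangle\big| .
\]
\end{lemma}

\begin{proof}
Otherwise there are $\lambda_n$ and $W_n$ with $\|W_n\|_X=1$, $\cN(W_n)>\eps$, and
\[
(1+|\lambda_n|)^{-1}\langle\brho(\lambda_n-L)W_n,\psi_k\rangle\to0\quad\text{for each }k.
\]
Along a subsequence $W_n\rightharpoonup W$, and $\cN(W)\ge\eps$ by compactness. The functionals $\langle\brho\,\cdot,\psi_k\rangle$ and $\langle\brho L\,\cdot,\psi_k\rangle$ are continuous on $X$. If $|\lambda_n|\to\infty$, we get $\brho W=0$. Otherwise a subsequence of $\lambda_n$ converges to some $\lambda$ with $2\Re\lambda\in\Sigma$, and $(\lambda-L)W=0$. In both cases $W=0$, a contradiction.
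\end{proof}

\subsection{Auxiliary estimates}\label{s:aux}
By (A1), we have pointwise
\begin{equation}\label{pointwise}
H(\rho|\brho)\asymp b^2+r^\gamma,\qquad |\Pi|+\beta\lesssim b^2+r^\gamma\lesssim\ell^2+G,\qquad
|\sigma-\brho b|\lesssim r,\qquad \beta\lesssim|b|+r .
\end{equation}
Suppose that $E\le1$. Recall that $|b|\le2$, that $r$ is bounded below where it is nonzero, and that $\|v\|_6+\|\ell\|_6\lesssim D^{1/2}$. Then \eqref{neumann} and the inequalities of H\"older and Sobolev give
\begin{equation}\label{basic}
\begin{gathered}
\|b\|_q^q\lesssim E\quad(2\le q<\infty),\qquad \|b\|_Y^2+\|r\|_q^q\lesssim E_*\quad(1\le q\le\gamma),\\
\|\ell\|_2+\|\ell\|_\infty\lesssim E^{1/2},\qquad \|\nabla\ell\|_\infty\lesssim E^{1/6},\qquad
\|m-rv\|_2+\|rv\|_{6/5}\lesssim E^{1/2},\\
\|bv\|_2+\|r\|_{6/5}\lesssim E^{1/3}D^{1/2},\qquad \|rv\|_{6/5}\lesssim E_*^{2/3}D^{1/2},\qquad
\|v\|_2\lesssim E^{1/2}+D^{1/2}.
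\end{gathered}
\end{equation}
For the last bound, note that the set $\{z<1/2\}$ has measure $O(E)$.

A function of time is called {\it negligible}, and written ``$\negl$'', if for a.e.\ $t$ its modulus is at most
\[
\cN(W)D^{1/2}+CE^{1/6}D,
\]
for some compact seminorm $\cN$ and constant $C$ independent of the solution. Negligible terms are $O(D)$.

\begin{lemma}\label{Rlem}
When $E\le1$,
\begin{equation}\label{Rbound}
|\cR|\le C_1\int|\dv\bu|\,G+\negl\le CD .
\end{equation}
Moreover, there are $C_0,\kappa_0$ such that every $\cE$-solution, of any size, satisfies
\begin{equation}\label{gronwall}
E(t)+\int_0^t(D+|\cR|)\,d\tau\le C_0\,\cE\,e^{\kappa_0t}.
\end{equation}
\end{lemma}

\begin{proof}
The first and third terms of $\cR$ are bounded by a multiple of
\[
\int\omega(|v|+|\ell|+|h|)|v|+\big(\|rv\|_{6/5}+\|r\|_{6/5}\big)\|v\|_6,
\]
which is negligible. The second is bounded by $C_1\int|\dv\bu|G+C\int\omega\ell^2$. This proves \eqref{Rbound}.

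For arbitrary $E$, use $\int\omega|b||v|\le\|\omega\|_3\|b\|_2\|v\|_6$ and $r|v|\le r+\rho|v|^2$ to get $|\cR|\le CE+\frac\mu2\|\nabla v\|_2^2$. Since $D\le\|\nabla v\|_2^2+CE$, Gronwall's inequality gives \eqref{gronwall}.
\end{proof}

\begin{lemma}\label{testlem}
Let $\psi\in C_c^\infty(\Omega;\R^4)$. When $E\le1$, we have $|\langle Z,\psi\rangle|\le C_\psi E^{1/2}$ for every $t$. For a.e.\ $t$, we have $|\langle Z,\psi\rangle|\le C_\psi D^{1/2}$ and
\[
\langle Z,\psi\rangle=\langle\brho W,\psi\rangle+n_1,\qquad
\frac{d}{dt}\langle Z,\psi\rangle=\langle\brho LW,\psi\rangle+n_2,\qquad
|n_1|+|n_2|\le C_\psi E^{1/2}D^{1/2}.
\]
\end{lemma}

\begin{proof}
In divergence form,
\[
\brho LW=\Big(-\dv(\brho b\bu+\brho v),\ -\dv(\brho v\otimes\bu)-\nabla(p'(\brho)\brho b)+\cA v+\brho bg-\brho v\cdot\nabla\bu\Big).
\]
Comparing with \eqref{perteq}, we see that $|n_1|+|n_2|$ is bounded by $C_\psi$ times the integral of $r+|\sigma||v|+\rho|v|^2+|\Pi|$ over the support of $\psi$. The second term contributes at most $C(\|b\|_2+\|r\|_{6/5})\|v\|_6$, and each of the others at most $CE_*$. The bounds on $\langle Z,\psi\rangle$ follow from this and \eqref{basic}.
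\end{proof}

Next, we test the momentum equation with fields built from $b$. Let $\cB$ be the Bogovskii operator of $\Omega_{R_0}$ \cite[Chapter 3]{NS}. It is a right inverse of $\dv$ on functions of mean zero, is bounded from $L^q$ to $W^{1,q}_0$ for $1<q<\infty$, and preserves $C_c^\infty$. It also satisfies $\|\cB\dv F\|_q\le C_q\|F\|_q$ for fields $F\in W^{1,q}$ with zero normal trace.

We use the two operators
\[
\cC_0F:=\zeta F+\cB\dv(\eta F),\qquad \cC_\chi F:=\brho\chi F\quad(\chi\in C_c^1(\Omega)).
\]
Each maps $W^{1,q}$ fields tangent to $\partial\Omega$ boundedly into $W^{1,q}_0$, and extends to a bounded operator on $L^q$. Moreover, $\dv\cC_0F=\dv F$, and $\cC_0F=F$ for $|x|>R_0$. Integrating by parts in $\int\brho v\cdot\nabla\psi$, we therefore have
\begin{equation}\label{C0}
\Big|\int\brho v\cdot\cC_0\nabla\psi\Big|\lesssim\|\nabla v\|_2\|\psi\|_{H^1},\qquad v\in H^1_0,\quad\psi\in H^1 .
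\end{equation}

\begin{lemma}\label{momlem}
Let $E\le1$, let $\cC$ be $\cC_0$ or $\cC_\chi$, and set $\varphi:=-\cC\nabla\ell$. Then $M:=\int m\cdot\varphi$ is absolutely continuous, $|M|\le CE$, and
\[
M'=\int P\dv\varphi-a(v,\varphi)+I+\negl,\qquad I:=\int\brho v\cdot(\varphi_t+\bu\cdot\nabla\varphi).
\]
If $\cC=\cC_0$, then $|I|\lesssim\|\nabla v\|_2D^{1/2}$. If $\cC=\cC_\chi$, then $I$ and $M$ are negligible. In the latter case all constants and seminorms may depend on $\chi$.
\end{lemma}

\begin{proof}
({\it Bounds on $\varphi$.}) In \eqref{beq} we have
\[
\|bv+h\bu\|_2+\|f_0\|_2\lesssim D^{1/2},\qquad \|bv+h\bu\|_6\lesssim1+D^{1/2}.
\]
By \eqref{neumann} and \eqref{basic}, it follows that, for $2\le q<\infty$,
\begin{equation}\label{phibounds}
\|\varphi\|_{H^1}\lesssim E_*^{1/2},\quad \|\varphi\|_{W^{1,q}}+\|\dv\varphi\|_\infty\lesssim1,\quad
\|\ell_t\|_{H^1}+\|\varphi_t\|_2\lesssim D^{1/2},\quad \|\varphi_t\|_6\lesssim1+D^{1/2}.
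\end{equation}
In particular, $|M|\le\|m-rv\|_2\|\varphi\|_2+\|rv\|_{6/5}\|\varphi\|_6\lesssim E$.

({\it Use of $\varphi$ as a test function.}) Since $P\in L^2+L^1$, we need approximations in $C_c^\infty(\Omega)$ that converge in $H^1\cap W^{1,q}$, $q$ large, and have bounded divergence. For $\zeta\varphi$, we cut off at infinity and mollify. The field $\eta\varphi$ is the sum of $\cB\dv(\eta\varphi)$ and a solenoidal field in $W^{1,q}_0(\Omega_{R_0})$. We approximate the latter by solenoidal test fields, and $\dv(\eta\varphi)$ boundedly and a.e.\ by test functions of mean zero. Mollifying also in time, we obtain from \eqref{perteq}
\[
M'=\int P\dv\varphi-a(v,\varphi)+I+\int\sigma v\cdot(\varphi_t+\bu\cdot\nabla\varphi)
+\int m\cdot(v\cdot\nabla\varphi)+\int(\sigma g-m\cdot\nabla\bu)\cdot\varphi .
\]

({\it Error terms.}) We bound the last three integrals in turn. Since $|\sigma|\lesssim|b|+r$, the first is
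\[
\lesssim\|bv\|_2D^{1/2}+\|rv\|_{6/5}(1+D^{1/2})\lesssim E^{1/3}D+E_*^{2/3}(D^{1/2}+D)\lesssim E^{1/6}D .
\]
For the second, let $\gamma_0:=\min(\gamma,2)$ and $1/q:=2/3-1/\gamma_0\in(0,1/6]$. Interpolation gives $\|m-rv\|_3\lesssim(ED)^{1/4}$, so this integral is at most
\[
\|m-rv\|_3\|v\|_6\|\nabla\varphi\|_2+\|r\|_{\gamma_0}\|v\|_6^2\|\nabla\varphi\|_q\lesssim E^{1/2}D .
\]
The third is $\lesssim\|\omega^{1/2}\varphi\|_2D^{1/2}+E^{1/3}D$. Here $\|\omega^{1/2}\varphi\|_2$ is a compact seminorm of $W$, because $b\mapsto\varphi$ is bounded from $Y$ to $H^1_0$.

({\it The term $I$.}) For $\cC_0$, use \eqref{C0} with $\psi=\ell_t$, together with $\int\brho v\cdot(\bu\cdot\nabla\varphi)=-\int\brho(\bu\cdot\nabla v)\cdot\varphi$. For $\cC_\chi$, both $|I|$ and $|M|$ are $\lesssim\|v\|_{L^2({\rm supp}\,\chi)}D^{1/2}+E^{1/3}D$.
\end{proof}

\subsection{Nonlinear damping estimate}\label{s:damping}
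The following estimate requires no spectral hypothesis.

\begin{proposition}[Damping modulo compact terms]\label{damping}
For each $\bar\kappa\ge0$ there are $\delta,C>0$ and a compact seminorm $\cN$ with the following property. If an $\cE$-solution has $E\le\delta$ on $[0,T]$, then, for $0\le\kappa\le\bar\kappa$ and a.e.\ $t\le T$,
\begin{equation}\label{dampest}
y_\kappa(t)\le C\big(\cE+y_\kappa'(t)\big)+\int_0^te^{-\kappa\tau}\cN(W)^2\,d\tau .
\end{equation}
\end{proposition}

\begin{proof}
Take $\delta\le1$ so small that $|\ell|\le1/2$, and split the pressure as
\[
P=P_1+P_2,\qquad P_1:=p(\rho)-p(\brho(1+\ell)),\qquad P_2:=p(\brho(1+\ell))-p(\brho).
\]
Where $z\le2$, we have $\rho-\brho(1+\ell)=\brho h$, and so $P_1h\ge ch^2$ by (A1). Where $z>2$, we have $h\ge1/2$ and $P_1\ge p(\rho)-p(3\rho/4)\ge c\rho^\gamma$. Since $h$ is bounded, we conclude that
\begin{equation}\label{monotone}
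P_1h\ge cG,\qquad |P_2|\lesssim|\ell|,\qquad \nabla P_2\cdot\nabla\ell\ge c|\nabla\ell|^2-C\omega|\ell||\nabla\ell| .
\end{equation}

({\it Global pressure estimate.}) Let $M_0$ be the functional of Lemma \ref{momlem} for $\cC_0$. Then $\dv\varphi=h$, and $\int P_2h=\int\nabla P_2\cdot\nabla\ell$. By \eqref{monotone} and Young's inequality,
\begin{equation}\label{M0}
M_0'\ge c_2D-C_2\|\nabla v\|_2^2+\negl,\qquad |M_0|\le C_2E .
\end{equation}

({\it Interior damping of the density.}) Let $0\le\chi\in C_c^1(\Omega)$, and let $M_\chi$ be the functional for $\cC_\chi$. Now
\[
\dv\varphi=\brho\chi h-\nabla(\brho\chi)\cdot\nabla\ell,\qquad \curl\varphi=-\nabla(\brho\chi)\times\nabla\ell,
\]
and $a(v,\varphi)=\int(\mu\curl v\cdot\curl\varphi+\nu\dv v\dv\varphi)$. In $a(v,\varphi)$ and $\int P\dv\varphi$, the terms with a factor $\ell$, $\nabla\ell$, or $P_2$ are negligible. To see this, recall that $\|\ell\|_{H^1(\Omega_R)}$ is a compact seminorm, that $|P|\lesssim|b|+r^\gamma$, and that $\|\nabla\ell\|_\infty\int r^\gamma\lesssim E^{1/6}D$. Therefore
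\[
M_\chi'=\int\brho\chi P_1h-\nu\int\brho\chi\,b\dv v+\negl
\]
On the other hand, testing \eqref{betaeq} with $\chi$ and using $\beta\lesssim|b|+r$, we get
\[
\frac{d}{dt}\int\brho\chi\beta=-\int\brho\chi\,b\dv v+\int\brho\beta\,\bu\cdot\nabla\chi+\negl
\]
We eliminate the term in $\dv v$ between these identities. By \eqref{monotone} and $\beta\lesssim\ell^2+G$,
\begin{equation}\label{Mchi}
\frac{d}{dt}\Big(\nu\int\brho\chi\beta-M_\chi\Big)+c_3\int\chi G\le C_3\|\bu\cdot\nabla\chi\|_\infty D+\negl,
\end{equation}
{\it where $c_3$ and $C_3$ do not depend on $\chi$.} Since \eqref{Mchi} contains no term $\|\nabla v\|_2^2$, we may add an arbitrarily large multiple of it to the energy inequality.

({\it Combination.}) Fix $\alpha>0$ with $\alpha C_2\le\min(\mu,1/2)$, and put $A:=C_1\|\dv\bu\|_\infty/c_3$. By Lemma \ref{cutoff}, choose first a compact set $K\subset\Omega$ off which $C_1|\dv\bu|\le\alpha c_2/4$. Then choose $\chi$ equal to $1$ on $K$, with $AC_3\|\bu\cdot\nabla\chi\|_\infty\le\alpha c_2/4$. Set
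\[
V:=E-\alpha M_0+A\nu\int\brho\chi\beta\ge0 .
\]
Combining $J(t)\le\cE$ with \eqref{Rbound}, \eqref{M0}, and \eqref{Mchi} gives
\[
V(t)+\frac{\alpha c_2}{2}\int_0^tD\,d\tau\le C\cE+AM_\chi(t)+\int_0^t\negl\,d\tau,\qquad 0\le t\le T .
\]
Drop $V$, and average this inequality over times $t'\in[0,t]$ with respect to the probability measure that has density $\kappa e^{-\kappa t'}$ and an atom of mass $e^{-\kappa t}$ at $t$. Since $M_\chi$ is negligible, we find, for a.e.\ $t$,
\[
\frac{\alpha c_2}{2}\,y_\kappa(t)\le C\cE+Ce^{-\kappa t}D(t)+\int_0^te^{-\kappa\tau}\big(\cN(W)D^{1/2}+C\delta^{1/6}D\big)\,d\tau .
\]
For small $\delta$, Young's inequality yields \eqref{dampest}, with a multiple of this $\cN$.
\end{proof}

\section{Nonlinear stability}\label{s:stab}
We now bring in the spectral condition, in order to control the last term in \eqref{dampest}.

\begin{proposition}[Vertical estimate]\label{vertical}
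Let $\Sigma$ be free, $\cN$ a compact seminorm, and $\eps>0$. There are $\delta,C>0$ such that, if an $\cE$-solution has $E\le\delta$ on $[0,T]$, then, for $\kappa\in\Sigma$ and a.e.\ $t\le T$,
\[
\int_0^te^{-\kappa\tau}\cN(W)^2\,d\tau\le\eps\,y_\kappa(t)+C\big(\cE+y_\kappa'(t)\big).
\]
\end{proposition}

\begin{proof}
For $\Re\lambda=\kappa/2$, let $\widehat w(\lambda):=\int_0^te^{-\lambda\tau}w(\tau)\,d\tau$. Lemma \ref{testlem} gives, for each test function $\psi$,
\[
\langle\brho(\lambda-L)\widehat W,\psi\rangle=\langle Z(0),\psi\rangle-e^{-\lambda t}\langle Z(t),\psi\rangle+\widehat n_2-\lambda\widehat n_1 .
\]
The squared moduli of the first two terms on the right are at most $C_\psi\cE$ and $C_\psi y_\kappa'(t)$.

Apply Lemma \ref{reslem} to $\widehat W(\lambda)$, with $\eps'$ in place of $\eps$. Square, and integrate along the line $\Re\lambda=\kappa/2$, on which $(1+|\lambda|)^{-2}$ has integral at most $2$. Plancherel's theorem for Hilbert space valued functions gives
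\[
\int_0^te^{-\kappa\tau}\cN(W)^2\,d\tau\le2\eps'^2y_\kappa(t)+C_{\eps'}\big(\cE+y_\kappa'(t)+\delta\,y_\kappa(t)\big).
\]
Choose first $\eps'$ and then $\delta$ small.
\end{proof}

This gives the key lemma, on which both main theorems rest.

\begin{lemma}\label{keylem}
Let $\Sigma$ be free. There are $\delta\in(0,1]$ and $C_*>0$ such that, if an $\cE$-solution has $E\le\delta$ on $[0,T]$, then
\begin{equation}\label{key}
y_\kappa(t)\le C_*\cE+e^{-(T-t)/C_*}\,y_\kappa(T),\qquad\kappa\in\Sigma,\quad0\le t\le T .
\end{equation}
\end{lemma}

\begin{proof}
Propositions \ref{damping} and \ref{vertical}, with $\eps=1/2$, give $y_\kappa\le C_*(\cE+y_\kappa')$ a.e. Hence $e^{-t/C_*}(y_\kappa(t)-C_*\cE)$ is nondecreasing.
\end{proof}

For a single value of $\kappa$, \eqref{key} still permits exponential growth. We exclude it by using finitely many values of $\kappa$ in succession.

\begin{proposition}\label{global}
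Assume $(\mathcal D)$. For $\cE$ sufficiently small, every $\cE$-solution satisfies
\begin{equation}\label{globalest}
\sup_{t\ge0}E(t)+\int_0^\infty D\,dt\le C\cE .
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta,C_*$ be given by Lemma \ref{keylem} for $\Sigma=[0,\kappa_0+1]$.

({\it Bound on long finite intervals.}) Suppose that $E\le\delta$ on $[0,2T]$. Since $e^{-T/C_*}\le e^{-\tau/(2C_*)}$ for $\tau\le2T$, \eqref{key} gives
\[
y_\kappa(T)\le C_*\cE+y_{\kappa+1/(2C_*)}(2T),\qquad\kappa\in\Sigma .
\]
Let $k$ be the least integer with $k/(2C_*)\ge\kappa_0+1$. By \eqref{gronwall}, $y_\kappa\le(\kappa_0+1)C_0\cE$ at all times when $\kappa\ge\kappa_0+1$. Iterating $k$ times from $\kappa=0$, we obtain
\begin{equation}\label{finite}
y_0(T)\le C'\cE\qquad\text{whenever }E\le\delta\text{ on }[0,2^kT],
\end{equation}
where $C':=kC_*+(\kappa_0+1)C_0$ {\it is independent of $T$.}

({\it Continuation.}) Set $S(t):=\cE+y_0(t)$. If $E\le\delta$ on $[0,t)$, then the shifted solution $(\rho,u)(t+\cdot)$ is a $C''S(t)$-solution for a fixed constant $C''$. Indeed, its energy balance is at most $\cE+\int_0^t|\cR|\,d\tau$, and \eqref{Rbound} applies. In particular, $E(t)\le C''S(t)$. Fix $T$, and then $\eps_1>0$, such that
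\[
e^{-T/C_*}(1+C'C'')\le\tfrac12,\qquad C_0C''\eps_1e^{\kappa_02^kT}\le\delta .
\]
Assume $2(1+C_*)\cE<\eps_1$. The set of $t\ge0$ such that $E\le\delta$ on $[0,t)$ and $S(t)\le\eps_1$ is a closed interval containing $0$. Let $t$ belong to it.

By \eqref{gronwall} for the shifted solution, $E\le\delta$ on $[0,t+2^kT]$. By \eqref{finite} for the shifted solution, $S(t+T)\le(1+C'C'')S(t)$. Finally, \eqref{key} for the original solution, with $\kappa=0$, gives
\[
S(t)\le(1+C_*)\cE+e^{-T/C_*}S(t+T)\le(1+C_*)\cE+\tfrac12S(t).
\]
Thus $S(t)\le2(1+C_*)\cE<\eps_1$. As $S$ is continuous, the interval extends beyond $t$. It is therefore all of $[0,\infty)$, and \eqref{globalest} follows.
\end{proof}

To obtain decay, we must estimate the low frequencies, which $D$ does not control. Let $\cF$ be the Fourier transform on $\R^3$, and let
\[
L_\infty(\sigma,m):=\big(-u_\infty\cdot\nabla\sigma-\dv m,\ -u_\infty\cdot\nabla m-p'(\rho_\infty)\nabla\sigma+\rho_\infty^{-1}\cA m\big)
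\]
be the limit of $L$ at infinity.

\begin{lemma}\label{lowlem}
Let $\omega\in L^{q_0}$ with $6/5\le q_0\le3/2$. Put $\vartheta:=3/q_0-3/2\in[1/2,1]$ and $\Theta:=E^{(1-\vartheta)/2}D^{\vartheta/2}+D^{1/2}$. If $E\le1$ at all times, then, for a.e.\ $t$ and all $0<k\le1$,
\begin{equation}\label{low}
E(t)^{1/2}\lesssim\|\cF(\zeta Z(0))\|_{L^2(|\xi|\le k)}+k^{3/2}\int_0^t\Theta\,d\tau+k^{-1}D(t)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
({\it High frequencies.}) By \eqref{pointwise} and \eqref{basic}, $E\lesssim\|\zeta\brho W\|_2^2+D$. We have
\[
\zeta\brho W=\zeta\brho(\ell,v)+(\zeta\brho h,0).
\]
The gradient of the first term, and the second term itself, are $O(D^{1/2})$ in $L^2$. Also, $Z-\brho W=(\sigma-\brho b,\sigma v)$ is $O(D^{1/2})$ in $L^2+L^{6/5}$. By the Plancherel and Hausdorff--Young theorems,
\[
E^{1/2}\lesssim\|\cF(\zeta Z)\|_{L^2(|\xi|\le k)}+k^{-1}D^{1/2}.
\]

({\it Low frequencies.}) Equations \eqref{perteq} have the form $Z_t-L_\infty Z=F_0+\partial F_1+\partial^2F_2$, where $\partial^j$ stands for a homogeneous constant-coefficient operator of order $j$, and
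\[
|F_0|\lesssim\omega|Z|,\qquad |F_1|+|F_2|\lesssim\omega_1(|Z|+|v|)+|m||v|+|\sigma||v|+\ell^2+G .
\]
Let $q_0'$ be the exponent conjugate to $q_0$. We have $|Z|+|v|\lesssim(|\ell|+|v|)+|h|+(r+r|v|)$. By \eqref{basic} and interpolation, these three groups are $O(\Theta)$ in $L^{q_0'}$, $L^2$, and $L^{6/5}$, respectively. Moreover, $\omega\in L^{q_0}\cap L^\infty$ and $\omega_1\in L^{3q_0/(3-q_0)}\cap L^\infty$. The quadratic terms satisfy
\[
\big\|(|m-rv|+|b|)|v|+\ell^2\big\|_{3/2}+\big\|r|v|^2+r|v|+G\big\|_1\lesssim D^{1/2}.
\]
Altogether,
\[
\|F_0\|_1+\|F_1\|_{L^1+L^{3/2}}+\|F_2\|_{L^1+L^{3/2}}\lesssim\Theta .
\]

The function $\zeta Z$ solves an equation of the same form on $\R^3$. Indeed, commuting with $\zeta$ only adds to $F_0$ and $F_1$ compactly supported terms that are $O(\Theta)$ in $L^1$. Now
\[
\|\cF F\|_{L^2(|\xi|\le k)}\lesssim\min\big(k^{3/2}\|F\|_1,\ k^{1/2}\|F\|_{3/2}\big),
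\]
so the Fourier transform of the source is $O(k^{3/2}\Theta)$ in $L^2(|\xi|\le k)$. The symbol of $L_\infty$ generates a contraction for the quadratic form $p'(\rho_\infty)|\cF\sigma|^2+|\cF m|^2$. Duhamel's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
({\it Stability.}) Apply Proposition \ref{global} with $\cE=E(0)$. This gives the first part of \eqref{mainest}. It also gives \eqref{locest}, since the inner integral there is at most $C_RD$.

({\it Convergence.}) Use Lemma \ref{lowlem} with $q_0=3/2$. Since $D\in L^1(0,\infty)$,
\[
\int_0^{2t}\Theta\,d\tau\le\int_0^{2t}(D^{1/4}+D^{1/2})\,d\tau=o(t^{3/4}).
\]
Since $Z(0)\in L^2+L^{6/5}$, the first term on the right of \eqref{low} tends to zero with $k$. Taking $k=t^{-1/2}$, we get $E(\tau)\le o(1)+CtD(\tau)$ for a.e.\ $\tau\in[t,2t]$. Averaging proves the second part of \eqref{mainest}.

If the solution is admissible, its shift by $t'$ is an $(E(t')+E(0)e^{-t'})$-solution. For $\eps_0$ small, Proposition \ref{global} therefore gives
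\begin{equation}\label{restart}
\sup_{t\ge t'}E(t)+\int_{t'}^\infty D\,dt\le C\big(E(t')+E(0)e^{-t'}\big),\qquad t'\ge0 .
\end{equation}
As $\liminf_{t\to\infty}E(t)=0$, we conclude that $E(t)\to0$.

({\it Rate.}) Under (A3) we have $\vartheta>1/2$. Let $N_0:=E(0)^{1/2}+\|Z(0)\|_1$, and let $d_j^2$ be the left side of \eqref{restart} at $t'=2^j$. By H\"older's inequality,
\[
\int_0^1\Theta\,d\tau\lesssim N_0,\qquad \int_{2^i}^{2^{i+1}}\Theta\,d\tau\lesssim2^{i(1-\vartheta/2)}d_i .
\]
Choose $t'\in[2^j,2^{j+1}]$ at which \eqref{low} holds and $D(t')\le2^{-j}d_j^2$. Apply \eqref{restart}, and then \eqref{low} with $k=A2^{-j/2}$, where $1\le A\le2^{j/2}$. For $x_j:=2^{3j/4}d_j$, this yields
\[
x_{j+1}\le CA^{-1}x_j+CA^{3/2}\Big(N_0+\sum_{i=0}^j2^{-i(2\vartheta-1)/4}x_i\Big).
\]
Fix $A$ with $CA^{-1}\le1/2$. Then fix $j_0$ with $2^{j_0/2}\ge A$ and $CA^{3/2}\sum_{i>j_0}2^{-i(2\vartheta-1)/4}\le1/4$. By \eqref{globalest}, $x_i\lesssim N_0$ for $i\le j_0$. Hence $x_{j+1}\le\frac34\max_{i\le j}x_i+CN_0$ for $j\ge j_0$. It follows that $\sup_jx_j\lesssim N_0$, which gives \eqref{rate}.
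\end{proof}

\section{Nonlinear instability}\label{s:instab}
Let $W_e\in L^2$ be an eigenfunction of $L$ with eigenvalue $\lambda_e$, normalized so that $\Re W_e\ne0$. Set $W_{\rm lin}(t):=\Re(e^{\lambda_et}W_e)$. Choose $(s^\eps,v^\eps)\in C_c^\infty(\Omega)$ converging to $\Re W_e$ in $L^2$ as $\eps\to0$, slowly enough that $\eps(s^\eps,v^\eps)\to0$ in every $H^k$. The data
\begin{equation}\label{data}
\rho(0)=\brho(1+\eps s^\eps),\qquad u(0)=\bu+\eps v^\eps
\end{equation}
satisfy $E(0)\le C_4\eps^2$.

\begin{lemma}\label{tangent}
For any choice of weak solutions with data \eqref{data}, $W/\eps\rightharpoonup W_{\rm lin}$ in $L^2(0,T;X)$ for every $T$, as $\eps\to0$.
\end{lemma}

\begin{proof}
By \eqref{gronwall}, every sequence $\eps\to0$ has a subsequence along which $W/\eps$ converges weakly, for every $T$, to some $W^0$ with $\int_0^T\|W^0\|_X^2dt\le Ce^{\kappa_0T}$. In Lemma \ref{testlem}, $n_1$ and $n_2$ are $O(\eps^2)$ in $L^2(0,T)$, and $Z(0)/\eps\to\brho\,\Re W_e$. Hence $\widetilde W:=W^0-W_{\rm lin}$ satisfies
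\[
\langle\brho\widetilde W(t),\psi\rangle=\int_0^t\langle\brho L\widetilde W,\psi\rangle\,d\tau
\]
for all test functions $\psi$. For large $\lambda$, the Laplace transform of $\widetilde W$ is thus an element of $X$ annihilated by $\lambda-L$. It vanishes by Lemma \ref{speclem}(i) and \eqref{linen}. Therefore $\widetilde W=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\Re\lambda_e>0$. By Lemma \ref{speclem}, there is $\kappa\in(0,2\Re\lambda_e)$ such that $\{\kappa\}$ is free. Take $\delta,C_*$ from Lemma \ref{keylem}. Since $\int_0^\infty e^{-\kappa t}\|W_{\rm lin}\|_X^2\,dt=\infty$, we may fix $T_1$ such that the integral over $[0,T_1]$ exceeds $C_*C_4+2$. By Lemma \ref{tangent} and weak lower semicontinuity, for small $\eps$ every weak solution with data \eqref{data} has
\[
y_\kappa(T_1)\ge C_*E(0)+\eps^2 .
\]

Suppose that $E\le\delta$ on $[0,T]$, with $T\ge T_1$. The bounds $|\cR|\le CE+\frac\mu2\|\nabla v\|_2^2$ and $D\le\|\nabla v\|_2^2+CE$ give $y_0(t)\le C(1+t)$ for $t\le T$. So $y_\kappa(T)\le C$. Now \eqref{key} gives $\eps^2\le Ce^{-(T-T_1)/C_*}$, and hence $T\le C|\log\eps|$.
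\end{proof}

\section{Existence of weak solutions and spectral stability of small flows}\label{s:exist}
We use the following facts from the Lions--Feireisl theory, under (A1).

\medskip
(F1) On a bounded smooth domain, with no-slip condition and bounded force, all finite-energy data generate a global renormalized finite-energy weak solution \cite{Li,FNP,F}. It satisfies the relative energy inequality with respect to any time-independent pair in $C^1\times C^2$ whose density is positive and whose velocity vanishes on the boundary \cite[Theorem 2.1 and \S3.2.2]{FJN}.

(F2) Consider such solutions $(\rho_n,u_n)$ on domains exhausting $\Omega$. Suppose that, on bounded subsets of $[0,\infty)\times\Omega$, the forces and data are eventually independent of $n$, and the energies and the $L^2_tH^1_x$ norms of $u_n$ are bounded. Then a subsequence converges to a renormalized solution with the same data and with the time continuity in Definition \ref{weakdef}. Locally in $[0,\infty)\times\Omega$, $\rho_n$ converges strongly in $L^\gamma$, and $u_n$, $\nabla u_n$, $\rho_nu_n$, $\rho_nu_n\otimes u_n$ converge weakly to the corresponding expressions in the limit. See \cite[Chapter 6]{F} and \cite[Chapter 7]{NS}.

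\begin{proof}[Proof of Proposition \ref{exist}]
({\it Weak solutions.}) Let $U\in C_c^\infty(\{|x|<4\})$ be solenoidal and equal to $u_\infty$ for $|x|\le2$. On $\Omega_{4n}$, define
\[
\brho_n:=\rho_\infty+\theta(|x|/n)(\brho-\rho_\infty),\qquad \bu_n:=U(x/n)+\theta(|x|/n)(\bu-u_\infty),
\]
and $f_n:=\bu_n\cdot\nabla\bu_n+(\nabla p(\brho_n)-\cA\bu_n)/\brho_n$. These agree with $\brho,\bu,f$ on $\Omega_n$. The function $\dv(\brho_n\bu_n)$ is supported in $\{n\le|x|\le2n\}$ and is $O(\omega+\omega_1/n)$, so it tends to zero in $L^2\cap L^\infty$. On $\{|x|>R\}$, the $L^\infty$ norm of $\nabla\bu_n$ and the $L^3\cap L^\infty$ norm of $\nabla^2\bu_n$ tend to zero as $R\to\infty$, uniformly in $n\ge R$.

Apply (F1) with force $f_n$, taking the given data on $\Omega_n$ and $(\brho_n,\bu_n)$ elsewhere. Define $E_n,\cR_n,J_n$ by \eqref{E} relative to $(\brho_n,\bu_n)$. The relative energy inequality reads
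\[
J_n(t)\le E(0)-\int_0^t\!\!\int_{\Omega_{4n}}\frac{p'(\brho_n)}{\brho_n}(\rho_n-\brho_n)\dv(\brho_n\bu_n)\,dx\,d\tau
\le E(0)+o(1)\int_0^t(1+E_n)\,d\tau .
\]
As in Lemma \ref{Rlem}, this bounds $E_n$ and $\int_0^t\|\nabla v_n\|_2^2\,d\tau$ on bounded time intervals. Hence (F2) applies.

In $\int_0^t\cR_n\,d\tau$, the contribution of any compact subset of $\Omega$ converges. That of $\{|x|>R\}$ is uniformly small for large $R$, by the bounds on $\nabla\bu_n$ and $\nabla^2\bu_n$. That of a thin layer along $\partial\Omega$ is also uniformly small. For the pressure term this holds because $\dv\bu$ vanishes on $\partial\Omega$, and for the other two by H\"older's inequality and $\gamma>3/2$. By lower semicontinuity, the limit satisfies $J(t)\le E(0)$ for a.e.\ $t$. Since $E$ is convex in $(\rho,m)$, the function $J$ is lower semicontinuous in $t$, and the inequality holds for all $t$.

({\it Admissibility.}) We restart the solution whenever it has lost too much energy; compare the use of concatenation in \cite{BFH}. By \eqref{gronwall} we may assume $E(0)>0$. Let $t_0:=0$. Given a weak solution with $J(t)\le J(t_k)$ for $t\ge t_k$, set
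\[
t_{k+1}:=\inf\{t\ge t_k:\ J(t)\le J(t_k)-E(0)e^{-t}\}.
\]
If $t_{k+1}=\infty$, we stop. Otherwise the infimum is attained, by lower semicontinuity, and $t_{k+1}>t_k$. We then replace the solution after time $t_{k+1}$ by a weak solution with data $(\rho,m)(t_{k+1})$. The result is a weak solution with $J(t)\le J(t_{k+1})$ for $t\ge t_{k+1}$.

By \eqref{gronwall}, $J$ is bounded below on bounded intervals, uniformly in $k$. So the $t_k$ have no finite accumulation point. For the final solution, if $t_k\le t'<t_{k+1}$ and $t\ge t'$, then $J(t)\le J(t_k)<J(t')+E(0)e^{-t'}$. This proves (i).

({\it Small flows: velocity.}) Let $\eps:=\|\omega\|_{3/2}+\|\omega\|_\infty$ be small. Then $\|\omega_1\|_\infty\lesssim\eps$, so the constants in \eqref{linen} and \eqref{C0} are uniform. Let $W=(s,v)\in X$ solve $LW=\lambda W$ with $\Re\lambda\ge0$. We claim that
\begin{equation}\label{smallv}
\|\nabla v\|_2^2\lesssim\eps\|W\|_X^2 .
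\end{equation}
For $\lambda\ne0$, this follows from Lemma \ref{speclem}(i) and \eqref{linen}.

For $\lambda=0$, let $S_n$ be the Fourier multiplier $\theta(n|\xi|)$, and put $V_n:=S_n(\zeta W)$ and $W_n:=W-\zeta V_n$. Then $\nabla V_n\to0$ in $H^1$, $W_n\in L^2$, and $W_n\to W$ in $X$. Since $\omega_1\in L^3\cap L^\infty$ and $\omega\in L^{3/2}\cap L^\infty$, we have
\[
L_\infty(\zeta W)=L_\infty(\zeta W)-\zeta LW\in L^{6/5}+\partial L^2\subset\dot H^{-1}(\R^3),
\]
and $L(\zeta V_n)-\zeta L_\infty V_n\to0$ in $L^{6/5}\cap L^2$. The first fact implies that $L_\infty V_n=S_nL_\infty(\zeta W)\to0$ in $\dot H^{-1}\cap L^2$. Hence $LW_n=-L(\zeta V_n)\in L^2$ and $(LW_n,W_n)_0\to0$. Applying \eqref{linen} to $W_n$ and passing to the limit proves \eqref{smallv}.

({\it Small flows: density.}) Write $s=h+\ell$ as in \eqref{norms}, and let $\varphi:=-\cC_0\nabla\ell\in H^1_0$. Test the equation
\[
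-\nabla(\brho p'(\brho)s)=\brho(\lambda v+\bu\cdot\nabla v+v\cdot\nabla\bu-sg)-\cA v
\]
with $\varphi^*$. The field $\varphi+\nabla\ell$ is solenoidal, tangent to $\partial\Omega$, and of bounded support. So the left side gives $\int\brho p'(\brho)|h|^2+\int\nabla(\brho p'(\brho)\ell)\cdot\nabla\ell^*$, whose real part is at least $(c-C\eps)\|s\|_Y^2$.

If $\lambda\ne0$, the first equation reads $\lambda s=-\dv(h\bu)+h\dv\bu-\bu\cdot\nabla\ell-\brho^{-1}\dv(\brho v)$. It holds against $H^1(\Omega)$ by Lemma \ref{cutoff}, so \eqref{neumann} gives $\|\lambda\ell\|_{H^1}\lesssim\|W\|_X$. The term containing $\lambda$ is therefore controlled by \eqref{C0}. In all cases the right side is $O(\|\nabla v\|_2\|W\|_X+\eps\|W\|_X^2)$. Thus $\|W\|_X\lesssim\|\nabla v\|_2$ for small $\eps$, and \eqref{smallv} gives $W=0$. This proves (ii).
\end{proof}

\end{document}
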